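\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Integer polynomials and random lattices]
{Integer polynomials, random lattices and algebraic numbers of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of integer polynomials of degree at most $d$ and Mahler measure at most $T$ is asymptotic to the corresponding volume whenever $T\ge d^{1+\delta}$. This gives an asymptotic formula for the number of algebraic numbers of bounded height as the degree tends to infinity.
\end{abstract}
\maketitle

\section{Introduction}

By Northcott's theorem there are finitely many algebraic numbers of given degree and bounded height. If the degree is fixed and the height grows, their number is governed by the volume of a region in the space of coefficients~\cite{CV,MV}. Much less is known when the height is fixed and the degree grows. The region is not convex, its dimension tends to infinity, and only the logarithm of the count has been determined~\cite{Du}.

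The question behind this paper is whether the volume still gives the right answer in that regime. We prove that it does. The logarithmic height may even tend to zero, at a rate which is optimal up to a constant factor.

One step of our proof uses a formula of Farmer, Mezzadri and Snaith~\cite{FMS}. They computed the Jacobian from the coefficients of a self-reciprocal polynomial to its zeros, and found that Lebesgue measure on the coefficients becomes a random matrix ensemble. We apply their Jacobian to a self-reciprocal polynomial attached to a lattice. This enters the proof of an exact expression for Mahler measure as an average over lattices, which makes Poisson summation available.

\subsection{Integer polynomials}

Integrals over the unit circle are taken with respect to normalized arc length unless another measure is shown. For $w\ge0$ put $G(w)=\exp\int\log w$. The \emph{Mahler measure} of $f(z)=a\prod(z-\xi_j)$ is
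\[
M(f)=G(|f|)=|a|\prod\max(1,|\xi_j|),
\]
and $M(0)=0$. It is multiplicative, and is at least $1$ for nonzero integer polynomials. An algebraic number of degree $d$ with primitive minimal polynomial $f$ has \emph{height} $M(f)^{1/d}$.

Throughout, $d\ge1$ and
\[
n=d+1,\qquad s=n/2,\qquad m=\lceil d/2\rceil,
\]
so that $m\le s\le m+\frac12$. We identify the real polynomials of degree at most $d$ with $\R^n$, and write
\[
N(d,T)=\#\{f\in\Z^n: M(f)\le T\},\qquad
V_d=\operatorname{vol}\{f\in\R^n:M(f)\le1\}.
\]

Chern and Vaaler~\cite{CV} evaluated $V_d$ and proved that $N(d,T)\sim V_dT^{d+1}$ for fixed $d$. Masser and Vaaler~\cite{MV} deduced the number of algebraic numbers of fixed degree and large height. The uniform error term in~\cite{CV} is useful only when $\log T$ is at least of order $d\log d$, and the explicit error terms of Grizzard and Gunther~\cite{GG} need $\log T$ of order $d^2$. A fixed height $H$ corresponds to $T=H^d$, which is outside both ranges.

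For smaller $T$, Dubickas and Konyagin~\cite{DK} gave upper and lower bounds for $N(d,T)$ which are more than exponentially far apart. Dubickas~\cite{Du} showed that for fixed $H>1$ there are $H^{d^2+o(d^2)}$ algebraic numbers of degree at most $d$ and height at most $H$. Orloski and Sardari~\cite{OS} count algebraic integers with prescribed distribution of conjugates to comparable logarithmic precision.

\subsection{Random lattices}

For $\alpha=(\alpha_0,\dots,\alpha_{2m-1})\in(-1,1)^{2m}$ define monic polynomials by the Szeg\H{o} recursion
\begin{equation}\label{eq:szego}
\Phi_0=1,\qquad \Phi_{k+1}=z\Phi_k-\alpha_k\Phi_k^*,\qquad \Phi_k^*(z)=z^k\Phi_k(1/z).
\end{equation}
By Verblunsky's theorem~\cite{Si}, these are the first orthogonal polynomials of a conjugation-invariant probability measure $\nu$ on the unit circle. The moments of $\nu$ up to order $2m$ are polynomials in $\alpha$, and $\int|\Phi_k|^2d\nu=\prod_{j<k}(1-\alpha_j^2)$. Put
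\[
\lambda_k=\prod_{j=k}^{2m-1}(1-\alpha_j^2)^{-1},\qquad
Q_\alpha[w]=\lambda_0\int w\,d\nu,
\]
where $w$ is a real cosine polynomial of degree at most $2m$. Then $\lambda_0\ge\lambda_1\ge\dots\ge1$, and
\begin{equation}\label{eq:Q}
Q_\alpha(f):=Q_\alpha[|f|^2]=\sum_{k=0}^d\lambda_ky_k^2
\qquad\text{for }f=\sum_{k=0}^dy_k\Phi_k\in\R^n .
\end{equation}
Thus $\Z^n$, with the form $Q_\alpha$, is a Euclidean lattice whose Gram--Schmidt lengths are $\lambda_k^{1/2}$. We average over these lattices with the infinite product measure $\rho=\prod_{j<2m}\rho_j$, where
\[
d\rho_j=\frac{d\alpha_j}{\sqrt{1-\alpha_j^2}}\quad(j\text{ even}),\qquad
d\rho_j=\frac{d\alpha_j}{1+\alpha_j}\quad(j\text{ odd}).
\]
In terms of the beta function, for $v>0$,
\begin{equation}\label{eq:beta}
\int(1-\alpha_j^2)^vd\rho_j=
\begin{cases}B(\frac12,v+\frac12),&j\text{ even},\\ B(\frac12,v),&j\text{ odd}.\end{cases}
\end{equation}
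The product of these two values is $\pi/v$.

\subsection{Results and discussion}

\begin{theorem}\label{thm:poly}
Let $\delta>0$ and $\kappa=\delta/(6+6\delta)$. Uniformly for $d\ge1$ and $T\ge d^{1+\delta}$,
\[
N(d,T)=V_d\,T^{d+1}\bigl(1+O_\delta(T^{-\kappa})\bigr).
\]
\end{theorem}

\begin{theorem}\label{thm:numbers}
Let $\delta>0$ and $\kappa'=\delta/(12+6\delta)$. If $d$ is large in terms of $\delta$ and $\log H\ge(1+\delta)(\log d)/d$, then the number of algebraic numbers of degree $d$ and height at most $H$ is
\[
\frac{d\,V_d}{2\zeta(d+1)}\,H^{d(d+1)}\bigl(1+O_\delta(H^{-\kappa'd})\bigr).
\]
The same formula holds for degree at most $d$.
\end{theorem}

In particular, for each fixed $H>1$ the Masser--Vaaler formula remains true as $d\to\infty$, with exponentially small relative error. As far as we know, no asymptotic formula was previously available for any fixed $H>1$.

Some lower bound on $T$ is needed. We have $V_d^{1/d}\sim e\sqrt{2\pi/d}$ (see Appendix~A), so the main term in Theorem~\ref{thm:poly} tends to zero when $T\le\sqrt d/7$, whereas $N(d,T)\ge1$. Hence the exponent $1+\delta$ cannot be replaced by anything below $\frac12$, and the lower bound for $\log H$ is best possible up to a factor $2+2\delta$. We do not decide what happens for $T$ between $\sqrt d$ and $d^{1+\delta}$.

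Both theorems rest on the following identity. It says that every polynomial sees the random lattices in the same way, apart from a scaling by its Mahler measure.

\begin{theorem}\label{thm:identity}
Let $w$ be a strictly positive cosine polynomial of degree at most $2m$. The image of $\rho$ under $\alpha\mapsto\log(Q_\alpha[w]/G(w))$ is the measure $\pi^mu^{m-1}du/(m-1)!$ on $(0,\infty)$.
\end{theorem}

For $\Re p>0$ put
\[
\psi(p)=\frac{\pi^m}{(m-1)!}\int_0^\infty\exp(-pe^u)\,u^{m-1}du .
\]
The theorem, and $m$ integrations by parts, give
\begin{equation}\label{eq:psi}
\int e^{-pQ_\alpha[w]}d\rho=\psi\bigl(pG(w)\bigr),\qquad
\Bigl(-p\frac d{dp}\Bigr)^m\psi(p)=\pi^me^{-p}.
\end{equation}
So after a regularization, $\sum_f e^{-pM(f)^2}$ is an $m$th derivative of an average of theta series. Most of our work goes into showing that neither the regularization nor the derivatives spoil the estimate which comes from Poisson summation.

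Several ingredients are borrowed. The Jacobian in Lemma~\ref{lem:jacobian} below is equivalent to one found by Killip and Nenciu~\cite{KN}; we derive it from~\cite{FMS}. The proof of Theorem~\ref{thm:identity} is a high temperature limit of their ensembles. Such limits are known to produce Dirichlet processes~\cite{NTT}, and in that language the theorem is a form of the Cifarelli--Regazzoni identity~\cite{CR}. Bounding a theta series by Gram--Schmidt lengths is standard in lattice cryptography~\cite{GPV}.

Section~\ref{sec:proofs} deduces the theorems from three lemmas. The first lemma is proved in Section~\ref{sec:jacobian}, and the other two in Sections~\ref{sec:regular} and~\ref{sec:irregular}. Appendix~A recovers the value of $V_d$.

\section{Proofs of the theorems}\label{sec:proofs}

We begin with the change of variables. Let $0<\theta_1<\dots<\theta_J<\pi$, and let $t_1,\dots,t_J$ be positive with sum $1$. Let $\nu$ give mass $t_j/2$ to each of $e^{\pm i\theta_j}$, and let $\alpha_0,\dots,\alpha_{2J-2}$ be the coefficients in~\eqref{eq:szego} for its orthogonal polynomials. Write $\Delta$ for the Vandermonde determinant of the $2J$ atoms.

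\begin{lemma}\label{lem:jacobian}
The map $(\theta,t)\mapsto\alpha$ is a bijection onto $(-1,1)^{2J-1}$. Up to constant factors depending only on $J$,
\begin{gather*}
\prod_{k=0}^{2J-2}d\rho_k=d\theta_1\cdots d\theta_J\,\frac{dt_1\cdots dt_{J-1}}{t_1\cdots t_J},\\
\prod_{k=0}^{2J-2}(1-\alpha_k^2)^{2J-1-k}=|\Delta|^2\prod_{j=1}^J t_j^2 .
\end{gather*}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:identity}]
Fix $v>0$ and take $J>m$. Multiply the first formula of the lemma by the $v/(2J)$ power of the second, and normalize to a probability measure. We compute the expectation of $(\int w\,d\nu)^{-v}$ in both sets of variables and let $J\to\infty$. This random variable is bounded.

The $\alpha_k$ are independent, with laws proportional to $(1-\alpha_k^2)^{v(2J-1-k)/(2J)}d\rho_k$. By~\eqref{eq:beta}, the joint law of the first $2m$ of them tends in total variation to $(v/\pi)^m\lambda_0^{-v}d\rho$. The expectation therefore tends to $(v/\pi)^m\int Q_\alpha[w]^{-v}d\rho$.

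In the other variables, $t$ is independent of $\theta$ and has the Dirichlet distribution with all parameters $v/J$. The classical Dirichlet integral gives
\[
\mathbb E_t\Bigl(\sum_jt_jw(e^{i\theta_j})\Bigr)^{-v}=\exp\Bigl(-\frac vJ\sum_j\log w(e^{i\theta_j})\Bigr).
\]
Relative to independent uniform angles in $(0,\pi)$, the unordered angles have density $|\Delta|^{v/J}/\mathbb E|\Delta|^{v/J}$. The numerator is at most $(2J)^v$ by Hadamard's inequality. The denominator is at least $1$ by Jensen's inequality, since $\log|\Delta|$ has mean zero for uniform angles. For uniform angles, a fixed deviation of $J^{-1}\sum\log w(e^{i\theta_j})$ from $\log G(w)$ has probability exponentially small in $J$. So the expectation tends to $G(w)^{-v}$.

We conclude that $\int(Q_\alpha[w]/G(w))^{-v}d\rho=(\pi/v)^m$ for every $v>0$. This is the Laplace transform of the stated measure.
\end{proof}

From now on $\delta$ is fixed and $\eta=\delta/(1+\delta)=6\kappa$. Constants $C$ and $c$, and implied constants, are positive and depend at most on $\delta$. Bounded $T$ allows only finitely many $d$, so we may assume that $T$ is large in terms of $\delta$. Then
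\[
n\le T,\qquad d/T\le T^{-\eta}.
\]
For $L>0$ define the regularized measure
\[
M_L(f)=G(|f|^2+e^{-L})^{1/2}\ge M(f).
\]
We call $f\neq0$ \emph{$L$-regular} if $\log(M_L(f)/M(f))\le T^{-3}$.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
We need two estimates.

\begin{lemma}\label{lem:regular}
If $L=T^\kappa$ and $T\le X\le2T$, then
\[
\#\{f\in\Z^n:M_L(f)\le X\}=V_dX^n\bigl(1+O(T^{-\kappa})\bigr).
\]
\end{lemma}

\begin{lemma}\label{lem:irregular}
The number of nonzero $f\in\Z^n$ with $M(f)\le T$ which are not $T^\kappa$-regular is $O(V_dT^{n-1})$.
\end{lemma}

Lemma~\ref{lem:regular} with $X=T$ gives the lower bound. For the upper bound take $X=T\exp(T^{-3})$, so that $X^n=T^n(1+O(T^{-2}))$. Every $f$ counted by $N(d,T)$, including $f=0$, is then counted in one of the two lemmas.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:numbers}]
Put $T=H^d$ and $Y_k=k^{1+\delta/2}$, so that $Y_d/T\le T^{-\eta/2}$. Theorem~\ref{thm:poly}, with $\delta/2$ in place of $\delta$, has exponent $\kappa'$. By monotonicity it also gives
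\begin{equation}\label{eq:upper}
N(k,X)\ll V_k\max(X,Y_k)^{k+1}\qquad(k\ge1,\ X>0).
\end{equation}

The number of primitive polynomials counted by $N(d,T)$ is $\sum_{l\le T}\mu(l)(N(d,T/l)-1)$. Use Theorem~\ref{thm:poly} for $l\le T/Y_d$ and~\eqref{eq:upper} for larger $l$. Since $T(Y_d/T)^n\le T^{-1}$ for large $d$, the sum is
\[
\zeta(n)^{-1}V_dT^n\bigl(1+O(T^{-\kappa'})\bigr).
\]
By~\eqref{eq:ratios}, the polynomials of degree less than $d$ number
\begin{equation}\label{eq:lower}
N(d-1,T)\ll V_dT^n\sqrt d/T.
\end{equation}

A reducible primitive polynomial of degree $d$ has an integer factor $g$ of degree $k$ with $1\le k\le d/2$. We have $X\le M(g)<2X$ for some $X=2^j\le T$. For given $k$ and $X$ there are at most $N(k,2X)N(d-k,T/X)$ such polynomials. By~\eqref{eq:ratios}, $V_kV_{d-k}\le C^k(d/k)^{k/2}V_d$. If $T/X\ge Y_d$, then~\eqref{eq:upper} bounds the count by a constant times
\[
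V_kV_{d-k}(2XY_k)^{k+1}(T/X)^{d-k+1}\le V_dT^n(CY_d/T)^k.
\]
If $T/X<Y_d$, it bounds the count by a constant times
\[
V_kV_{d-k}(2T)^{k+1}Y_d^{d-k+1}\le V_dT^n\cdot C^dT(Y_d/T)^{d/2}.
\]
For large $d$, the sum over $k$ and $X$ is $O(V_dT^{n-\eta/3})$, and $\eta/3>\kappa'$.

Each remaining pair $\pm f$ accounts for $d$ algebraic numbers, which proves the first assertion. There are at most $dN(d-1,T)$ algebraic numbers of smaller degree and height at most $H$, so the second follows from~\eqref{eq:lower}.
\end{proof}

\section{Calculation of the Jacobian}\label{sec:jacobian}

We prove Lemma~\ref{lem:jacobian}. In this section $\doteq$ denotes equality up to a positive factor depending only on $J$.

For measures with exactly $2J$ atoms, Verblunsky's theorem~\cite{Si} gives a bijection with sequences $\alpha_0,\dots,\alpha_{2J-2}$ in the open unit disc and $\alpha_{2J-1}$ on the unit circle. The atoms are the zeros of $\Phi_{2J}$, and conjugation-invariant measures correspond to real sequences. For our measures $\alpha_{2J-1}=-\Phi_{2J}(0)=-1$. Writing $\Phi=\Phi_{2J-1}$, the atoms are therefore the zeros of the self-reciprocal polynomial
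\[
P=z\Phi+\Phi^*.
\]
Conversely, for any $\alpha\in(-1,1)^{2J-1}$ we have $P(\pm1)=\pm2\Phi(\pm1)\neq0$, because the zeros of $\Phi$ lie in the open disc. This gives the bijection.

Put $z_j=e^{i\theta_j}$, $x_j=2\cos\theta_j$, and
\[
A=\prod_j2\sin\theta_j,\qquad D=\prod_{j<k}|x_k-x_j|,
\]
so that $|\Delta|=AD^2$. Computing the Gram determinant of $1,z,\dots,z^{2J-1}$ in $L^2(\nu)$ in two ways gives
\begin{equation}\label{eq:gram}
\prod_{k=0}^{2J-2}(1-\alpha_k^2)^{2J-1-k}\doteq\Bigl(AD^2\prod t_j\Bigr)^2,
\end{equation}
which is the second formula of the lemma. For the first, we express Lebesgue measure $d\Phi$ on the free coefficients of $\Phi$ in both sets of variables.

In~\eqref{eq:szego} the constant term of $\Phi_{k+1}$ is $-\alpha_k$. Its other $k$ free coefficients come from those of $\Phi_k$ by applying the identity minus $\alpha_k$ times the reversal matrix. Hence, as in~\cite{Fam},
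\begin{equation}\label{eq:fam}
d\Phi=\prod_{k=0}^{2J-2}(1-\alpha_k)^{\lceil k/2\rceil}(1+\alpha_k)^{\lfloor k/2\rfloor}d\alpha_k .
\end{equation}

On the other hand, with $x=z+1/z$ we can write
\[
P=z^JU(x),\qquad z\Phi-\Phi^*=(z^2-1)z^{J-1}W(x),
\]
where $U$ and $W$ are monic of degrees $J$ and $J-1$. The map $\Phi\mapsto(P,W)$ is an affine bijection. By \cite[Lemma 2.2]{FMS}, the Jacobian from the $J$ free coefficients of $P$ to the angles has absolute value
\[
\prod_j|z_j-\bar z_j|\prod_{j<k}|z_k-z_j||z_k-\bar z_j|=AD.
\]
For fixed $P$ write $W=\sum_ju_jU(x)/(x-x_j)$, where $u_j=W(x_j)/U'(x_j)$ and $\sum u_j=1$. The Jacobian from $W$ to $u_1,\dots,u_{J-1}$ is the Vandermonde $D$. So
\begin{equation}\label{eq:dPhi}
d\Phi\doteq AD^2\,d\theta\,du.
\end{equation}

It remains to pass from $u$ to $t$. Let $h=\int|\Phi|^2d\nu=\prod_{k\le 2J-2}(1-\alpha_k^2)$. Taking the inner product of $\Phi$ with $P(z)/(z-z_j)$ gives $h=\frac12t_j|P'(z_j)\Phi(z_j)|$. Since
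\[
|P'(z_j)|=2\sin\theta_j\,|U'(x_j)|,\qquad |\Phi(z_j)|=\sin\theta_j\,|W(x_j)|,
\]
this says that
\begin{equation}\label{eq:tu}
t_j|u_j|=\frac h{\sin^2\theta_j\;U'(x_j)^2}.
\end{equation}
Thus $\log|u_j/u_J|+\log(t_j/t_J)$ depends only on $\theta$. Now $du/\prod|u_j|=\prod_{j<J}d\log|u_j/u_J|$, and likewise for $t$. So $du/\prod|u_j|=dt/\prod t_j$ for fixed $\theta$. Multiplying~\eqref{eq:tu} over $j$ and using~\eqref{eq:gram}, we find
\[
AD^2\prod|u_j|\doteq\frac{h^J}{AD^2\prod t_j}\doteq\prod_{k=0}^{2J-2}(1-\alpha_k^2)^{(k+1)/2}.
\]
Therefore~\eqref{eq:dPhi} becomes
\[
d\Phi\doteq\prod_k(1-\alpha_k^2)^{(k+1)/2}\,\frac{d\theta\,dt}{\prod t_j}.
\]
Comparison with~\eqref{eq:fam} leaves the factor $(1-\alpha_k^2)^{-1/2}$ for even $k$ and $(1+\alpha_k)^{-1}$ for odd $k$, as required. \qed

\section{Calculation of the lattice sums: regularized case}\label{sec:regular}

We prove Lemma~\ref{lem:regular}. The first two subsections will be used again in Section~\ref{sec:irregular}.

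\subsection{Moments}

For $0\le r\le n$ put
\[
\Pi_r=\prod_{k=r}^d\lambda_k^{-1/2}=\prod_{j=r}^{2m-1}(1-\alpha_j^2)^{(j+1-r)/2}.
\]
The two products agree because $2m-1\le d$. With $\beta_l=B(\frac12,\frac l2)$, formula~\eqref{eq:beta} gives
\begin{equation}\label{eq:Z}
Z:=\int\Pi_0\,d\rho=(\beta_2\beta_4\cdots\beta_{2m})^2 .
\end{equation}
Let $S=\sum_{k=0}^d\|\Phi_k\|_2^2$, with norms taken on the unit circle.

\begin{lemma}\label{lem:moments}
Let $\Lambda\ge1$ and $a\ge e^{-\Lambda}$. Put $I_0=1$ and $I_r=(Cd)^{r/2}(1+\Lambda/r)^{\lfloor r/2\rfloor}$ for $r\ge1$, with $C$ a suitable absolute constant. Then for $0\le r\le n$,
\[
\int e^{-a\lambda_0}\Pi_r\,d\rho\le I_rZ,\qquad
\int e^{-a\lambda_0}\Pi_rS\,d\rho\le n^4I_rZ .
\]
\end{lemma}

\begin{proof}
For $r=0$ use $e^{-a\lambda_0}\le1$. For $r\ge1$ put $v=\min(1,r/\Lambda)$ and use
\[
e^{-a\lambda_0}\le(a\lambda_0)^{-v}\le e^r\prod_{j<\min(r,2m)}(1-\alpha_j^2)^v.
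\]
The first integral now factors. Each even $j<r$ contributes $O(1)$ and each odd $j<r$ contributes $O(1/v)$. The indices $j\ge r$ contribute the product of the first $\max(2m-r,0)$ terms of
\[
\beta_2,\beta_2,\beta_4,\beta_4,\dots\ \ (r\text{ even}),\qquad
\beta_1,\beta_3,\beta_3,\beta_5,\dots\ \ (r\text{ odd}).
\]
Stirling's formula gives $\beta_l\asymp l^{-1/2}$ and $\beta_{l-1}\beta_{l+1}=\beta_l^2(1+O(l^{-2}))$. So in either case the product is at most $(C\sqrt d)^rZ$. This proves the first bound.

Normalize the product measure just integrated to a probability measure. For $j\ge r$ and $l=j+1-r$, it satisfies $|\mathbb E\alpha_j|\le1/(l+1)$ and $\mathbb E\alpha_j^2\le1/(l+1)$. On the unit circle $|\Phi_j^*|=|\Phi_j|$, and $\Phi_j$ is independent of $\alpha_j$. Hence~\eqref{eq:szego} gives
\[
\mathbb E\|\Phi_{j+1}\|_2^2\le\Bigl(1+\frac3{l+1}\Bigr)\mathbb E\|\Phi_j\|_2^2\le\Bigl(1+\frac1l\Bigr)^3\mathbb E\|\Phi_j\|_2^2.
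\]
For $j<r$ the same holds with the factor $4$. So $\mathbb ES\le4^rn^4$, and we absorb $4^r$ into $I_r$.
\end{proof}

Since $I_1$ does not involve $\Lambda$, we may let $a\to0$ to obtain
\begin{equation}\label{eq:Pi1}
\int\Pi_1\,d\rho\ll\sqrt d\,Z.
\end{equation}

\subsection{Theta series}

For $a>0$ let $\vartheta(a)=\sum_{l\in\Z}e^{-al^2}$. Poisson summation shows that
\begin{equation}\label{eq:shift}
\vartheta(a)=\sqrt{\pi/a}\;\vartheta(\pi^2/a),\qquad
\sum_{l\in\Z}e^{-a(l+x)^2}\le\vartheta(a)\quad(x\in\R).
\end{equation}
Given $\gamma>0$, let $q\ge C_1(\log T)/\gamma$, where $C_1$ is a large absolute constant. We claim that for $0\le r\le n$,
\begin{equation}\label{eq:levels}
\Pi_r\prod_{k=r}^d\vartheta(\pi^2\gamma/\lambda_k)\le(1+T^{-2})\sum_{j=r}^nq^{(j-r)/2}\,\Pi_j .
\end{equation}
Indeed, let $j$ be the least index in $[r,d]$ with $\pi^2\gamma/\lambda_j\ge4\log T$, or $j=n$ if there is none. The factors with $k\ge j$ are at most $1+3T^{-4}$, so their product is at most $1+T^{-2}$. The factors with $k<j$ are at most $(q\lambda_k)^{1/2}$, because $\vartheta(a)\le1+\sqrt{\pi/a}$. The left side is thus bounded by the $j$th term on the right.

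\subsection{Poisson summation}

Put $L=K=T^\kappa$ and $p_0=s/X^2$. For $\Re p>0$, formula~\eqref{eq:psi} with $w=|f|^2+e^{-L}$ gives
\[
F(p):=\sum_{f\in\Z^n}\psi\bigl(pM_L(f)^2\bigr)=\int\exp(-pe^{-L}\lambda_0)\sum_{f\in\Z^n}e^{-pQ_\alpha(f)}\,d\rho .
\]
By~\eqref{eq:Q} and Poisson summation,
\[
\sum_{f\in\Z^n}e^{-pQ_\alpha(f)}=\Bigl(\frac\pi p\Bigr)^s\Pi_0\sum_{\xi\in\Z^n}\exp\Bigl(-\frac{\pi^2}p\sum_{k=0}^d\frac{\langle\xi,\Phi_k\rangle^2}{\lambda_k}\Bigr),
\]
where $\langle\cdot,\cdot\rangle$ is the standard inner product of coefficient vectors. Since $\Phi_k$ is monic, $\langle\xi,\Phi_k\rangle-\xi_k$ depends only on $\xi_0,\dots,\xi_{k-1}$. Sum over $\xi_d,\xi_{d-1},\dots$ in turn and use~\eqref{eq:shift}. With $\gamma=\Re(1/p)$, the terms $\xi\ne0$ of the last sum have total modulus at most
\[
\prod_{k=0}^d\vartheta(\pi^2\gamma/\lambda_k)-1 .
\]
Together with~\eqref{eq:levels} and Lemma~\ref{lem:moments}, this shows that $F$ converges absolutely and locally uniformly, and so is holomorphic.

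Write $F(p)=(\pi/p)^sZ\,(1+E(p))$, and suppose that
\begin{equation}\label{eq:region}
|p|\le1,\qquad\Re p\ge e^{-L},\qquad\Re(1/p)\gg K^{-4}/p_0 .
\end{equation}
In the term $\xi=0$ we use $|e^{-x}-1|\le2|x|^{1/2}$ for $\Re x\ge0$, the identity $\lambda_0^{1/2}\Pi_0=\Pi_1$, and~\eqref{eq:Pi1}. In the other terms we use~\eqref{eq:levels} with $r=0$, and Lemma~\ref{lem:moments} with $\Lambda=2L$. This gives
\[
|E(p)|\ll\sqrt d\,e^{-L/2}+T^{-2}+\sum_{j\ge1}(CqdL)^{j/2}.
\]
We may take $q\ll K^4p_0\log T$, and then
\[
qdL\ll T^{5\kappa}(d/T)^2\log T\le T^{-7\kappa}\log T.
\]
Hence
\begin{equation}\label{eq:E}
E(p)\ll T^{-3\kappa}\qquad\text{in the region~\eqref{eq:region}}.
\end{equation}

\subsection{Differentiation}

By~\eqref{eq:psi},
\[
\Theta(p):=\sum_{f\in\Z^n}e^{-pM_L(f)^2}=\pi^{-m}\Bigl(-p\frac d{dp}\Bigr)^mF(p).
\]
The main term of $F$ contributes $\pi^{s-m}s^mZp^{-s}$, which equals $V_d\Gamma(s+1)p^{-s}$ by~\eqref{eq:volume}. We estimate the remainder at $p_1=p_0(1+iy)$, for real $|y|\le K$, by Cauchy's formula.

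Put $x=\pi/2-|\arg p_1|$ and $\sigma=\sin x=(1+y^2)^{-1/2}$. If $p=p_1e^\omega$ with $|\omega|\le\sigma$, then
\[
\pi/2-|\arg p|\ge x-\sin x\gg K^{-3},\qquad p_0\ll|p|\ll Kp_0 .
\]
So $p$ satisfies~\eqref{eq:region}. Apply Cauchy's formula in $\omega$ on the circle $|\omega|=\sigma$. By~\eqref{eq:E}, at $p=p_1$,
\begin{align*}
\Bigl|\Bigl(p\frac d{dp}\Bigr)^m\bigl(p^{-s}E(p)\bigr)\Bigr|
&\ll T^{-3\kappa}\,\frac{m!}{\sigma^m|p_1|^s}\int_0^{2\pi}e^{-s\sigma\cos\phi}d\phi\\
&\ll T^{-3\kappa}\,m!\,\sigma^{s-m}p_0^{-s}\,\frac{e^{s\sigma}}{\sqrt{s\sigma}}\\
&\ll T^{-3\kappa}\,s^mp_0^{-s}\,\sigma^{-1/2}e^{-s(1-\sigma)} .
\end{align*}
Here we used $|p_1|=p_0/\sigma$ and $m!\ll s^{m+1/2}e^{-s}$. It follows that
\begin{equation}\label{eq:char}
\frac{\Theta(p_0(1+iy))}{V_d\Gamma(s+1)p_0^{-s}}=(1+iy)^{-s}+O\bigl(T^{-3\kappa}\sigma^{-1/2}e^{-s(1-\sigma)}\bigr).
\end{equation}
We have $1-\sigma\ge\frac14\min(y^2,1)$. So the error term has integral over $|y|\le K$ at most
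\[
CT^{-3\kappa}\bigl(s^{-1/2}+K^{3/2}e^{-s/4}\bigr)\ll T^{-\kappa}s^{-1/2}.
\]

\subsection{The sharp cutoff}

The left side of~\eqref{eq:char} is the Fourier transform $\int e^{-iyx}d\mathfrak m(x)$ of the positive measure
\[
\mathfrak m=\frac{p_0^s}{V_d\Gamma(s+1)}\sum_{f\in\Z^n}e^{-p_0M_L(f)^2}\delta_{p_0M_L(f)^2}.
\]
The main term is the transform of $d\mathfrak g=x^{s-1}e^{-x}dx/\Gamma(s)$ on $(0,\infty)$. Since $s\ge1$, the density of $\mathfrak g$ is $O(s^{-1/2})$.

For any bounded interval $I$, Selberg's construction~\cite{Va} gives continuous integrable functions $g^-\le\mathbf 1_I\le g^+$ whose Fourier transforms are supported in $[-K,K]$, with $\int(g^+-g^-)\ll1/K$. These transforms are $O(1+|I|)$. Integrating $g^\pm$ against $\mathfrak m$ and $\mathfrak g$, we obtain
\[
|\mathfrak m(I)-\mathfrak g(I)|\ll(1+|I|)\,T^{-\kappa}s^{-1/2}.
\]
Since $p_0X^2=s$, the number of $f\in\Z^n$ with $M_L(f)\le X$ is
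\[
V_d\Gamma(s+1)p_0^{-s}\int_{-\infty}^se^x\,\mathfrak m\bigl((x,s]\bigr)\,dx .
\]
With $\mathfrak g$ in place of $\mathfrak m$, this is exactly $V_dX^n$. The error made is
\[
\ll V_dX^n\,\Gamma(s+1)s^{-s}\cdot T^{-\kappa}s^{-1/2}e^s\ll V_dX^nT^{-\kappa}.
\]
This proves Lemma~\ref{lem:regular}. \qed

\section{Calculation of the lattice sums: irregular case}\label{sec:irregular}

We prove Lemma~\ref{lem:irregular}. The idea is that an irregular polynomial is either very large somewhere on the unit circle, or so flat at one point that its low coefficients are determined by the others. Both events are rare.

\subsection{Small values}

The integral $\int(|z-\xi|/\max(1,|\xi|))^{-1/2}$ is bounded uniformly in $\xi$. H\"older's inequality and $M(f)\ge1$ therefore give
\begin{equation}\label{eq:negative}
\int|f|^{-1/(2d)}\ll1\qquad(0\ne f\in\Z^n).
\end{equation}
Since $\log(1+x)\le x^v/v$ for $0<v\le1$, we have
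\begin{equation}\label{eq:defect}
2\log\frac{M_L(f)}{M(f)}=\int\log\bigl(1+e^{-L}|f|^{-2}\bigr)\ll d\,e^{-L/(4d)} .
\end{equation}
So every such $f$ is $L$-regular when $L\ge20d\log T$.

Let $\mathcal E_L$ be the set of nonzero $f\in\Z^n$ with $M(f)\le T$ which are $2L$-regular but not $L$-regular. We shall prove that
\begin{equation}\label{eq:goal}
|\mathcal E_L|\ll V_dT^n\cdot T^Ce^{-cL}\qquad(T^\kappa\le L\le20d\log T).
\end{equation}
Summing over $L=2^jT^\kappa$ then gives Lemma~\ref{lem:irregular}.

Fix $L$ in this range. Put $c_0=10^{-3}$ and $r=\lceil c_0L/\log T\rceil$. Cut the unit circle into $\lceil T^{14}\rceil$ equal arcs.

\begin{lemma}\label{lem:flat}
Suppose $f\in\mathcal E_L$ and $\|f\|_\infty\le e^{c_0L}$. Then the midpoint $z_0$ of one of the arcs satisfies $|f^{(j)}(z_0)/j!|<\frac12$ for all $j<r$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the part of the circle where $|f|\le e^{-L/4}$, and $|\Omega|$ its normalized measure. Outside $\Omega$ the integrand in~\eqref{eq:defect} is at most $e^{-L/2}$. On $\Omega$ it is at most $8d|f|^{-1/(4d)}$. By the Cauchy--Schwarz inequality and~\eqref{eq:negative},
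\[
T^{-3}\ll e^{-L/2}+d\,|\Omega|^{1/2}.
\]
Hence $|\Omega|\ge T^{-9}$, and one of the arcs meets $\Omega$ in length at least $6T^{-23}$. Let $z_0$ be its midpoint.

Put $R=\lfloor L/(100\log T)\rfloor$, so that $r\le R\le d$. Choosing greedily, we find $R$ points of $\Omega$ within $4T^{-14}$ of $z_0$, at mutual distances at least $T^{-24}$.

Write $f=\sum f_j(z-z_0)^j$. Bernstein's inequality gives $|f_j|\le T^j\|f\|_\infty$. So at each chosen point the sum over $j<R$ has modulus at most
\[
e^{-L/4}+2\|f\|_\infty(4T^{-13})^R.
\]
In each Lagrange basis polynomial for these points, the coefficient of $(z-z_0)^j$ has modulus at most $(8T^{10})^RT^{14j}$. Therefore, for $j<r$,
\[
|f_j|\le T^{14j}\bigl(T^{11R}e^{-L/4}+\|f\|_\infty T^{-2R}\bigr)\le e^{-L/10}+T^2e^{-L/200}<\tfrac12 . \qedhere
\]
\end{proof}

\subsection{Counting the two classes}

Put $X=T\exp(T^{-3})$, $p=s/(eX^2)$ and $a=pe^{-2L}$. For $\mathcal F\subset\mathcal E_L$ define
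\[
\Xi(\mathcal F)=\frac1Z\Bigl(\frac p\pi\Bigr)^s\int e^{-a\lambda_0}\sum_{f\in\mathcal F}e^{-pQ_\alpha(f)}\,d\rho .
\]
Each $f\in\mathcal F$ has $M_{2L}(f)\le X$, and $\psi$ decreases on the positive axis. So~\eqref{eq:psi} gives
\[
|\mathcal F|\,\psi(s/e)\le(\pi/p)^sZ\,\Xi(\mathcal F).
\]
Restricting the integral for $\psi(s/e)$ to $1\le u\le1+1/s$ shows that $\psi(s/e)\gg\pi^ms^{-m-1/2}$. By~\eqref{eq:volume} and Stirling's formula, $(\pi/p)^sZ\ll V_dT^n\pi^ms^{-m+1/2}$. Hence
\begin{equation}\label{eq:rankin}
|\mathcal F|\ll nV_dT^n\,\Xi(\mathcal F).
\end{equation}

We shall use~\eqref{eq:levels} with $q=C_1p\log T$, and Lemma~\ref{lem:moments} with $\Lambda=3L$. Since $qd\ll T^{-2\eta}\log T$, for $j\ge1$ we have
\begin{equation}\label{eq:terms}
q^{j/2}I_j\le\bigl(T^{-3\eta/2}(1+3L/j)\bigr)^{j/2}\le2^{-j/2}\exp(3T^{-\eta}L).
\end{equation}
When $j\ge r$ we have $L/j\ll\log T$, so the middle expression is also at most $T^{-\eta j/2}$.

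First let $\mathcal F$ consist of the $f\in\mathcal E_L$ which satisfy the conclusion of Lemma~\ref{lem:flat} at a given $z_0$. Such an $f$ is determined by its coefficients of index at least $r$. Otherwise two of them would differ by a polynomial of some degree $j<r$, and its $j$th Taylor coefficient at $z_0$ would be a nonzero integer of modulus less than $1$.

If $f=\sum a_kz^k=\sum y_k\Phi_k$, then $y_k-a_k$ depends only on $a_{k+1},\dots,a_d$. Discard the terms $k<r$ in~\eqref{eq:Q} and sum over $a_r,a_{r+1},\dots$ in turn. By~\eqref{eq:shift}, \eqref{eq:levels} and $p/\pi\le q$,
\begin{equation}\label{eq:primal}
\sum_{f\in\mathcal F}e^{-pQ_\alpha(f)}\le\prod_{k=r}^d\vartheta(p\lambda_k)\le2\Bigl(\frac\pi p\Bigr)^s\sum_{j=r}^nq^{j/2}\,\Pi_j .
\end{equation}
Lemma~\ref{lem:moments} now gives
\[
\Xi(\mathcal F)\ll\sum_{j\ge r}T^{-\eta j/2}\ll e^{-c_0\eta L/2}.
\]
There are $\lceil T^{14}\rceil$ choices of $z_0$.

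Next let $\mathcal F$ consist of the $f\in\mathcal E_L$ with $\|f\|_\infty>e^{c_0L}$. Since $\lambda_k\ge1$, the Cauchy--Schwarz inequality gives
\[
e^{2c_0L}<n\|f\|_2^2\le nS\,Q_\alpha(f).
\]
Put $p'=p(1-1/n)$. Then $xe^{-px}\le(n/p)e^{-p'x}$ for $x\ge0$, and $(p/p')^s\le2$. The argument for~\eqref{eq:primal} applies to all of $\Z^n$, with $0$ in place of $r$ and $p'$ in place of $p$. Hence
\[
\sum_{f\in\mathcal F}e^{-pQ_\alpha(f)}\le4e^{-2c_0L}\,\frac{n^2}p\,S\,\Bigl(\frac\pi p\Bigr)^s\sum_{j=0}^nq^{j/2}\,\Pi_j .
\]
The second bound in Lemma~\ref{lem:moments}, with~\eqref{eq:terms}, gives
\[
\Xi(\mathcal F)\ll T^C\exp(-2c_0L+3T^{-\eta}L)\ll T^Ce^{-c_0L}.
\]

By Lemma~\ref{lem:flat} these classes cover $\mathcal E_L$. So~\eqref{eq:rankin} yields~\eqref{eq:goal}, and Lemma~\ref{lem:irregular} follows. \qed

\renewcommand{\theequation}{A\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix A. The volume of the star body}

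The value of $V_d$ is due to Chern and Vaaler~\cite{CV}. We derive it from Theorem~\ref{thm:identity}, in the form used above.

Almost every $f\in\R^n$ has no zero on the unit circle. So~\eqref{eq:psi} and the Gaussian integral give
\[
\int_{\R^n}\psi(M(f)^2)\,df=\int\pi^s\,\Pi_0\,d\rho=\pi^sZ.
\]
By homogeneity, the set where $M(f)^2\le x$ has volume $V_dx^s$. The same integral therefore equals
\[
V_d\,s\int_0^\infty\psi(x)x^{s-1}dx=V_d\,\Gamma(s+1)(\pi/s)^m.
\]
With~\eqref{eq:Z} this gives
\begin{equation}\label{eq:volume}
V_d=\frac{\pi^{s-m}s^m}{\Gamma(s+1)}\,Z=\frac{\pi^{s-m}s^m}{\Gamma(s+1)}\prod_{l=1}^mB(\tfrac12,l)^2 .
\end{equation}
For $d=1,2,3,4$ the values are $4$, $8$, $128/9$ and $640/27$, in agreement with~\cite{CV}.

By Stirling's formula, $V_d\asymp e^ms^{m-s-1/2}Z$ and $B(\frac12,l)^2=(\pi/l)(1+O(1/l))$. It follows that $V_d^{1/d}\sim e\sqrt{2\pi/d}$ and $V_{d-1}/V_d\asymp\sqrt d$. In particular,
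\begin{equation}\label{eq:ratios}
V_k\le C^kk^{-k/2},\qquad V_{d-k}\le(C\sqrt d)^kV_d\qquad(1\le k<d).
\end{equation}

\begin{thebibliography}{99}

\bibitem{CV} S.-J. Chern and J. D. Vaaler, \emph{The distribution of values of Mahler's measure}, J. Reine Angew. Math. \textbf{540} (2001), 1--47.

\bibitem{CR} D. M. Cifarelli and E. Regazzoni, \emph{Distribution functions of means of a Dirichlet process}, Ann. Statist. \textbf{18} (1990), 429--442.

\bibitem{Du} A. Dubickas, \emph{Algebraic numbers with bounded degree and Weil height}, Bull. Aust. Math. Soc. \textbf{98} (2018), 212--220.

\bibitem{DK} A. Dubickas and S. V. Konyagin, \emph{On the number of polynomials of bounded measure}, Acta Arith. \textbf{86} (1998), 325--342.

\bibitem{Fam} A. T. Fam, \emph{The volume of the coefficient space stability domain of monic polynomials}, Proc. IEEE Int. Symp. Circuits and Systems, 1989.

\bibitem{FMS} D. W. Farmer, F. Mezzadri and N. C. Snaith, \emph{Random polynomials, random matrices and $L$-functions}, Nonlinearity \textbf{19} (2006), 919--936.

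\bibitem{GPV} C. Gentry, C. Peikert and V. Vaikuntanathan, \emph{Trapdoors for hard lattices and new cryptographic constructions}, Proc. 40th ACM STOC, 2008, 197--206.

\bibitem{GG} R. Grizzard and J. Gunther, \emph{Slicing the stars: counting algebraic numbers, integers, and units by degree and height}, Algebra Number Theory \textbf{11} (2017), 1385--1436.

\bibitem{KN} R. Killip and I. Nenciu, \emph{Matrix models for circular ensembles}, Int. Math. Res. Not. (2004), no.~50, 2665--2701.

\bibitem{MV} D. Masser and J. D. Vaaler, \emph{Counting algebraic numbers with large height I}, in Diophantine Approximation, Springer, 2008, 237--243.

\bibitem{NTT} F. Nakano, H. D. Trinh and K. D. Trinh, \emph{The spectral measures of random Jacobi matrices related to beta ensembles at high temperature and Dirichlet processes}, preprint.

\bibitem{OS} B. J. Orloski and N. Talebizadeh Sardari, \emph{A quantitative converse of Fekete's theorem}, arXiv:2304.10021.

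\bibitem{Si} B. Simon, \emph{Orthogonal Polynomials on the Unit Circle, Part 1}, Amer. Math. Soc., 2005.

\bibitem{Va} J. D. Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. \textbf{12} (1985), 183--216.

\end{thebibliography}
\end{document}
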